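\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cir}{\mathbb{S}^1}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\begin{center} {\bf On M\"obius-like groups of analytic diffeomorphisms of the circle} \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\bf Abstract:} {\Small A group of circle homeomorphisms is M\"obius-like if each of its elements is topologically conjugate to a M\"obius transformation. By \cite{K}, such a group need not be conjugate into $\PSL$, even if it acts minimally. It is asked in \cite{N} whether this can happen for a minimal group of real-analytic diffeomorphisms. We show that the answer depends on finite generation. Every finitely generated, minimal, M\"obius-like group of analytic diffeomorphisms is topologically conjugate into $\PSL$, and there is a countable one which is not. The main tool is a counting estimate which bounds the Schwarzian derivative along any simple path in the Cayley graph that stays away from the powers of two hyperbolic elements.}

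\vspace{1cm}

\section{Introduction}

We identify $\cir=\R/\Z$ with the projective line, so that $\PSL$ is a subgroup of $\Diff^{\omega}_{+}(\cir)$, the group of orientation preserving analytic diffeomorphisms. A subgroup of $\mathrm{Homeo}_{+}(\cir)$ is {\em M\"obius} if a single homeomorphism conjugates it into $\PSL$. It is {\em M\"obius-like} if each of its elements, taken separately, is conjugate to an element of $\PSL$. We denote by $\mathbf{M}$ the class of M\"obius-like groups, and by $\mathbf{\Phi}_2$ the larger class of groups whose non-trivial elements have at most two fixed points. A group is {\em minimal} if all its orbits are dense.

\medskip

On the line, the dynamics of the individual elements says a great deal about the group. By the theorems of H\"older and Solodov, a group whose non-trivial elements have at most one fixed point is isomorphic to a group of affine maps (see \cite{FF}). On the circle, the analogous expectation is wrong: Kova\v{c}evi\'c \cite{K} constructed minimal groups in $\mathbf{M}$ which are not M\"obius. Her examples come from a Denjoy type blow-up, which makes it natural to ask whether regularity rules them out. There are non-minimal analytic examples, and in Chapter 1 of \cite{N}, Navas raises the question of whether there are minimal ones.

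\medskip

The next two theorems answer this question.

\begin{thm}\label{thm:main} Let $\Gamma \leq \Diff^{\omega}_{+}(\cir)$ be finitely generated, minimal and M\"obius-like. Then $\Gamma$ is topologically conjugate to a subgroup of $\PSL$.
\end{thm}

\begin{thm}\label{thm:example} There is a countable, minimal, M\"obius-like subgroup of $\Diff^{\omega}_{+}(\cir)$ which is not topologically conjugate to a subgroup of $\PSL$.
\end{thm}

To describe the proof of Theorem \ref{thm:main}, we recall three notions.

\begin{defn} A minimal group $\Gamma \leq \mathrm{Homeo}_{+}(\cir)$ is {\em locally discrete} if no sequence of non-trivial elements of $\Gamma$ converges to the identity uniformly on a non-empty open arc.
\end{defn}

\begin{defn} A group $\Gamma \leq \mathrm{Homeo}_{+}(\cir)$ is a (discrete) {\em convergence group} if, for every $\delta>0$, all but finitely many elements of $\Gamma$ map the complement of some arc of length $\delta$ into some arc of length $\delta$.
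\end{defn}

By the theorem of Tukia, Gabai and Casson--Jungreis \cite{T, G, CJ}, {\em every convergence group is M\"obius}. By uniform continuity, a group is a convergence group as soon as one of its finite index subgroups is.

\begin{defn} Let $G\leq \mathrm{Homeo}_{+}(\cir)$ be a non-Abelian free group of finite rank, and let $\Sigma$ consist of the elements of a free basis and their inverses. A {\em ping-pong partition} for $G$ is a family $(U_s)_{s\in \Sigma}$ of pairwise disjoint non-empty sets, each a finite union of open arcs, such that $s(U_t)\subseteq U_s$ whenever $t\neq s^{-1}$.
\end{defn}

Theorem \ref{thm:main} is a consequence of four propositions. We prove the first two, and the other two are known.

\begin{prop}\label{prop:oneend} Let $\Gamma \leq \Diff^{3}_{+}(\cir)$ be a finitely generated, minimal, locally discrete group in $\mathbf{\Phi}_2$ with no invariant probability measure. If $\Gamma$ has one end, then it is a convergence group.
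\end{prop}

\begin{prop}\label{prop:free} A minimal free group in $\mathbf{M}$ which has a ping-pong partition is a convergence group.
\end{prop}

\begin{prop}[\cite{BCT}]\label{prop:bct} A minimal group in $\mathbf{\Phi}_2$ which has no invariant probability measure and is not locally discrete is M\"obius.
\end{prop}

\begin{prop}[\cite{AF, D, DKN}]\label{prop:ends} Let $\Gamma \leq \Diff^{\omega}_{+}(\cir)$ be finitely generated, minimal and locally discrete, with infinitely many ends. Then $\Gamma$ has a free subgroup of finite index which is minimal and has a ping-pong partition.
\end{prop}

\begin{rem} Here is how the last two statements are read off from the literature. Bonatti, Carnevale and Triestino \cite{BCT} prove that a group with no invariant probability measure, which is not locally discrete and whose non-trivial elements have at most $N$ fixed points, is conjugate to a dense subgroup of the $k$-fold cover of $\PSL$ for some $k$. Such a subgroup has elements with $2k$ fixed points, so $k=1$ when $N=2$.

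Now let $\Gamma$ be as in Proposition \ref{prop:ends}. Call it {\em expanding} if for every $x$ there is $g\in\Gamma$ with $g'(x)>1$. Deroin \cite{D} proves that a finitely generated, locally discrete, expanding group of analytic diffeomorphisms is a cocompact lattice in a finite cover of $\PSL$. Such a lattice has one end, so $\Gamma$ is not expanding. By \cite{AF}, a finitely generated, minimal, non-expanding group of analytic diffeomorphisms with infinitely many ends is virtually free. Let $G$ be a free normal subgroup of finite index in $\Gamma$. It has no finite orbit, so it has a unique minimal set. This set is $\Gamma$-invariant, hence $G$ is minimal. Finally, Deroin, Kleptsyn and Navas \cite{DKN} prove that a finitely generated, minimal, locally discrete, non-Abelian free group of analytic diffeomorphisms has a ping-pong partition; see also \cite{AA}, where this theorem is restated and generalized.
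\end{rem}

{\bf Proof of Theorem \ref{thm:main}.} Suppose that $\Gamma$ preserves a probability measure. By minimality this measure has full support and no atoms, so $\Gamma$ is conjugate to a group of rotations. Assume then that there is no invariant probability measure. By Proposition \ref{prop:bct}, we may also assume that $\Gamma$ is locally discrete. Since $\Gamma$ is not amenable, it has one end or infinitely many ends. It is a convergence group by Proposition \ref{prop:oneend} in the first case, and by Propositions \ref{prop:ends} and \ref{prop:free} in the second. Hence it is M\"obius. $\square$

\begin{rem} Most of the work is in the one-ended case. The earlier result on one-ended groups, due to Filimonov and Kleptsyn \cite{FK}, requires a finite presentation and a bound on the orders of torsion elements. Proposition \ref{prop:oneend} requires neither, and does not use analyticity. Two ingredients of its proof have appeared before. Pigeonholing elements which almost agree, so that their quotients conflict with discreteness, is a technique used on the interval in \cite{A1, A2} and on the circle in \cite{DKN, FK}. Summing the Schwarzian cocycle along paths, in connection with ends, is an idea from \cite{AF}. What we add is to make these estimates at all scales of an arc bounded by two repelling fixed points. The control can then be lost only near the powers of two specific elements. We do not treat groups with infinitely many ends in regularity lower than analytic.
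\end{rem}

Proposition \ref{prop:oneend} is proved in Section 2, and Proposition \ref{prop:free} in Section 3. Theorem \ref{thm:example} is proved in Section 4. There we start with a torsion group coming from Hirsch's foliation \cite{H} and, in the spirit of \cite{K}, add new generators inside its wandering arcs.

\medskip

{\bf Notations:} The length of an arc $J$ is $|J|$. Derivatives are taken in the coordinate of $\R/\Z$. The Schwarzian derivative of $g$ is $Sg=N'-\frac12N^2$, where $N=g''/g'$. It satisfies
\begin{equation}\label{eq:chain} S(h\circ g)=Sg+(Sh\circ g)\,(g')^2. \end{equation}
For an open arc $I=(a,b)$ and $x\in I$, we put
$$d(x)=d_I(x)=\min\{x-a,\ b-x\}, \qquad J_x=\left[x-\tfrac12 d(x),\ x+\tfrac12 d(x)\right],$$
$$\|g\|_I=\sup_{x\in I}\, d(x)^2|Sg(x)|, \qquad H_I(g)=\sup_{x\in I}\, d(x)g'(x).$$
A diffeomorphism is {\em hyperbolic} if it has exactly two fixed points, with derivative less than 1 at one of them and greater than 1 at the other. The second is its {\em repelling point}.

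\vspace{1cm}

\section{Groups with one end: bounding the Schwarzian derivative}

In this section $\Gamma$ satisfies the hypotheses of Proposition \ref{prop:oneend}. We fix a finite symmetric generating set $\Sigma$, and use the Cayley graph in which $g$ is joined to $sg$ for $s\in\Sigma$.

\begin{lem}\label{lem:hyp} The repelling points of the hyperbolic elements of $\Gamma$ are dense in $\cir$.
\end{lem}

{\bf Proof.} By minimality, it is enough to find one hyperbolic element. This is well known, but the argument is short. The group $\Gamma$ is not Abelian, so by H\"older's theorem some $u\neq 1$ has a non-empty set $Z$ of fixed points, and $|Z|\leq 2$. If $J\subset \cir\setminus Z$ is a compact arc, then $\sum_{k\in\Z}|u^k(J)|<\infty$, so the maps $u^k$ have bounded distortion on $J$. Therefore, as $k\to+\infty$, the maps $u^{\pm k}$ converge in $C^1$ on compact subsets of $\cir\setminus Z$ to locally constant maps $\tau_{\pm}:\cir\setminus Z\to Z$.

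All orbits are infinite, so B.H.~Neumann's lemma gives $\gamma\in\Gamma$ with $\gamma Z\cap Z=\emptyset$. The map $\gamma\tau_+$ sends the set $\gamma Z$ into itself, so its square fixes a point $p\in\gamma Z$. For large $k$, the element $v=(\gamma u^k)^2$ maps a small closed arc around $p$ into itself with derivative less than 1. In the same way, $\tau_-\gamma^{-1}$ sends $Z$ into itself, so $v^{-1}$ also has a fixed point with derivative less than 1. Since $\Gamma\in\mathbf{\Phi}_2$, the element $v$ is hyperbolic. $\square$

\medskip

Local discreteness enters only through the next lemma. For $Q>1$, let $F_Q$ be the set of all $g\in\Gamma$ such that $Q^{-1}\leq g'\leq Q$ on some arc of length $Q^{-1}$.

\begin{lem}\label{lem:finite} The set $F_Q$ is finite.
\end{lem}

{\bf Proof.} Suppose that $g_1,g_2,\dots$ are distinct elements of $F_Q$. Passing to a subsequence, we may assume that the bounds hold on a common arc and that $g_n$ converges uniformly on this arc to an injective map. Then the non-trivial elements $g_n^{-1}g_{n+1}$ converge to the identity uniformly on a smaller arc, which is impossible. $\square$

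\medskip

In the next four lemmas, $I$ is an open arc whose endpoints $\zeta_-,\zeta_+$ are the repelling points of hyperbolic elements $f_-,f_+\in\Gamma$. We write
$$W_I=\{f_-^k \ | \ k\geq 0\}\cup\{f_+^k \ | \ k\geq 0\}.$$
The first lemma is a form of the Koebe principle.

\begin{lem}\label{lem:koebe} Let $B\geq 4$ and $D=e^{4\sqrt B}$. If $\|g\|_I\leq B$, then
$$D^{-1}g'(x)\leq g'(y)\leq Dg'(x) \quad \text{for all } x\in I,\ y\in J_x.$$
\end{lem}

{\bf Proof.} Let $N=g''/g'$ and $\ell=d(x)/\sqrt B$. On $[x-\ell,x+\ell]\subseteq J_x$ we have $|Sg|\leq 4/\ell^2$. So $N'=\frac12N^2+Sg\geq \frac14N^2$ at every point of this arc where $|N|\geq 4/\ell$. Suppose that $N(x)\geq 4/\ell$. Then $N$ increases on $[x,x+\ell]$, and $(1/N)'\leq -\frac14$ there. This gives $1/N(x+\ell)\leq 0$, which is absurd. The case $N(x)\leq -4/\ell$ is excluded in the same way on $[x-\ell,x]$.

Thus $|N(x)|\leq 4\sqrt B/d(x)$ for all $x\in I$. In particular $|(\log g')'|\leq 8\sqrt B/d(x)$ on $J_x$, and we integrate. $\square$

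\begin{lem}\label{lem:zoom} There is $L\geq 1$ such that for every $x\in I$, some $\gamma_x\in W_I$ satisfies
$$L^{-1}\leq d(x)\gamma_x'(y)\leq L \quad \text{for all } y\in J_x.$$
\end{lem}

{\bf Proof.} Choose $0<\rho<|I|/2$ and $\lambda>1$ such that $f_{\pm}'\geq\lambda$ within distance $2\rho$ of $\zeta_{\pm}$. If $d(x)\geq\rho$, take $\gamma_x=1$. Otherwise we may assume by symmetry that $x=\zeta_-+d(x)$. Put $f=f_-$ and $T=[\zeta_-,\zeta_-+2d(x)]\supset J_x$, and let $k$ be the least integer with $|f^k(T)|\geq 2\rho$. Up to time $k$ the lengths grow by a factor of at least $\lambda$ at each step, so $\sum_{0\le j<k}|f^j(T)|\leq 2\rho\lambda/(\lambda-1)$. As $\log f'$ is Lipschitz, the distortion of $f^k$ on $T$ is bounded independently of $x$. Since $|T|=2d(x)$ and $2\rho\leq|f^k(T)|\leq 1$, we can take $\gamma_x=f^k$. $\square$

\medskip

We now come to the counting estimate. The point is that its constant does not depend on $x$.

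\begin{lem}\label{lem:count} For every $B\geq 4$ there is $C>0$ such that, for all $x\in I$ and $0<\eta\leq 1$,
$$\sum_{g} \big(d(x)g'(x)\big)^2\leq C\eta,$$
where the sum is over all $g\in\Gamma$ with $\|g\|_I\leq B$ and $d(x)g'(x)\leq\eta$.
\end{lem}

{\bf Proof.} Write $d=d(x)$. For $0<r\leq 1$, let
$$\mathcal{A}_r=\{g\in\Gamma \ | \ \|g\|_I\leq B,\ \ r/2<d\cdot g'(x)\leq r\}.$$
By Lemma \ref{lem:koebe}, every $g\in\mathcal{A}_r$ satisfies $\frac{r}{2Dd}\leq g'\leq \frac{Dr}{d}$ on $J_x$. Let $J'\subset J_x$ be the arc of radius $\frac{d}{8D^2}$ centered at $x$. Then $g(J_x)$ contains the arc of radius $\frac{r}{4D}$ centered at $g(x)$, while $g(J')$ lies within distance $\frac{r}{8D}$ of $g(x)$.

Cut the circle into at most $9D/r$ arcs of length at most $\frac{r}{8D}$. Suppose that $g,h\in\mathcal{A}_r$ send $x$ into the same arc. Then $h(J')\subseteq g(J_x)$. Hence $g^{-1}h$ maps $J'$ into $J_x$, with derivative between $(2D^2)^{-1}$ and $2D^2$. By Lemma \ref{lem:zoom}, the derivative of $\gamma_xg^{-1}h\gamma_x^{-1}$ lies between $(2D^2L^2)^{-1}$ and $2D^2L^2$ on the arc $\gamma_x(J')$, whose length is at least $(4D^2L)^{-1}$. Thus
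$$\gamma_xg^{-1}h\gamma_x^{-1}\in F_Q, \qquad Q=4D^2L^2.$$
For a given $g$, this leaves at most $|F_Q|$ choices of $h$. Therefore $|\mathcal{A}_r|\leq 9D|F_Q|/r$, and $\mathcal{A}_r$ contributes at most $9D|F_Q|\,r$ to the sum. Adding over $r=\eta,\eta/2,\eta/4,\dots$ proves the lemma with $C=18D|F_Q|$, which is finite by Lemma \ref{lem:finite}. $\square$

\begin{lem}\label{lem:wall} Let $B\geq 4$ and $\epsilon>0$. There are $\eta\in(0,\epsilon]$ and a finite set $F\subset\Gamma$ with the following property. Let $g_0,g_1,\dots,g_n$ be a path with distinct vertices in the Cayley graph, such that
$$\|g_0\|_I\leq B-1,\qquad H_I(g_0)\leq\eta, \qquad g_1,\dots,g_n\notin FW_I.$$
Then $H_I(g_n)\leq\eta$.
\end{lem}

{\bf Proof.} Let $M\geq 1$ be an upper bound for $|Ss|$ and $s'$, for all $s\in\Sigma$. Choose $0<\eta\leq\min\{\epsilon,1\}$ with $MC\eta\leq 1$, and put $F=F_{MDL/\eta}$. We show by induction on $t$ that $\|g_t\|_I\leq B$ and $H_I(g_t)\leq\eta$.

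Assume that this holds for $g_0,\dots,g_{t-1}$. These elements are distinct, so (\ref{eq:chain}) and Lemma \ref{lem:count} give, for every $x\in I$,
$$d(x)^2|Sg_t(x)|\leq B-1+M\sum_{j<t}\big(d(x)g_j'(x)\big)^2\leq B-1+MC\eta\leq B.$$
Thus $\|g_t\|_I\leq B$. Suppose that $H_I(g_t)>\eta$. Since $H_I(g_t)\leq MH_I(g_{t-1})\leq M$, there is $x\in I$ with $\eta<d(x)g_t'(x)\leq M$. By Lemmas \ref{lem:koebe} and \ref{lem:zoom}, the derivative of $g_t\gamma_x^{-1}$ lies between $\eta/(DL)$ and $MDL$ on the arc $\gamma_x(J_x)$, whose length is at least $1/L$. So $g_t\gamma_x^{-1}\in F$, contrary to the assumption $g_t\notin FW_I$. $\square$

\medskip

{\bf Proof of Proposition \ref{prop:oneend}.} Let $0<\delta<\frac14$. By Lemma \ref{lem:hyp}, the circle is covered by open arcs $I_1,\dots,I_m$ of length less than $\delta$ whose endpoints are repelling points of hyperbolic elements. Let $\Xi$ be the set of these endpoints. For each $\zeta\in\Xi$, fix a hyperbolic $f_\zeta\in\Gamma$ with repelling point $\zeta$, and use these elements to define the sets $W_{I_i}$. By compactness, there is $d_0>0$ such that every $x\in\cir$ lies in some $I_i$ with $d_{I_i}(x)\geq d_0$.

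If $\zeta\notin\overline{I_i}$, then $(f_\zeta^k)'$ tends to zero exponentially fast and uniformly on $\overline{I_i}$. By (\ref{eq:chain}), the number
$$B=4+\sup\{\|f_\zeta^k\|_{I_i} \ | \ k\geq 0,\ 1\leq i\leq m,\ \zeta\in\Xi\setminus\overline{I_i}\}$$
is therefore finite. Apply Lemma \ref{lem:wall} to each $I_i$, with this $B$ and with $\epsilon=\delta d_0$. Let $\eta_i$ be the resulting constants, and let $F$ be the union of the resulting finite sets. Put
$$\mathcal{W}=\{\phi f_\zeta^k \ | \ \phi\in F,\ \zeta\in\Xi,\ k\geq 0\}.$$
This is an infinite set. For $\phi\in F$ and $\zeta\notin\overline{I_i}$, we have $H_{I_i}(\phi f_\zeta^k)\to 0$ as $k\to\infty$, and
$$\|\phi f_\zeta^k\|_{I_i}\leq B-4+\sup|S\phi|\cdot H_{I_i}(f_\zeta^k)^2.$$
So there is a finite set $E\subset\Gamma$ such that for every $g_0\in\mathcal{W}\setminus E$, some $\zeta\in\Xi$ satisfies
\begin{equation}\label{eq:start} \|g_0\|_{I_i}\leq B-1 \ \text{ and } \ H_{I_i}(g_0)\leq\eta_i \quad \text{whenever } \zeta\notin\overline{I_i}. \end{equation}

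Remove $E$ from the Cayley graph. Since $\Gamma$ has one end, one of the remaining components contains all but finitely many elements of $\Gamma$. In particular, it meets $\mathcal{W}$. Let $g$ be any element of this component, and let $g_0,\dots,g_n=g$ be a shortest path in the component from $\mathcal{W}$ to $g$. Its vertices are distinct, $g_0\in\mathcal{W}\setminus E$, and $g_1,\dots,g_n\notin\mathcal{W}$. Take $\zeta$ as in (\ref{eq:start}). By Lemma \ref{lem:wall}, $H_{I_i}(g)\leq\delta d_0$ whenever $\zeta\notin\overline{I_i}$.

Now let $x$ be at distance at least $\delta$ from $\zeta$, and choose $I_i\ni x$ with $d_{I_i}(x)\geq d_0$. Then $\zeta\notin\overline{I_i}$, so $g'(x)\leq\delta$. Hence $g$ maps the complement of an arc of length $2\delta$ into an arc of length $\delta$. This holds for all but finitely many $g$, and $\delta$ is arbitrary. $\square$

\vspace{1cm}

\section{Ping-Pong Partitions}

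This section contains the proof of Proposition \ref{prop:free}, which uses no differentiability. Let $G\in\mathbf{M}$ be a minimal free group with a ping-pong partition $(U_s)_{s\in\Sigma}$, and put $K_s=\overline{U_s}$. Each $K_s$ is a proper subset of the circle with finitely many components, all of them non-degenerate closed arcs. For $s\neq t$, the set $K_s\cap K_t$ is finite.

For a reduced word $w=s_1\dots s_n$ and an infinite reduced word $e=s_1s_2\dots$, let
$$K_w=s_1\dots s_{n-1}(K_{s_n}),\qquad K_e=\bigcap_{n\geq 1}K_{s_1\dots s_n}.$$
These sets have the following properties.

\medskip

(i) If $v$ is a prefix of $w$, then $K_w\subseteq K_v$. Distinct words of the same length, finite or infinite, give sets with finite intersection.

\medskip

(ii) If the last letter of $w$ survives in the reduced form of $gw$, then $g(K_w)=K_{gw}$. Hence $g(K_e)=K_{ge}$ for every infinite reduced word $e$.

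\medskip

(iii) For each $n\geq 1$, the sets $K_w$ with $|w|=n$ cover $\cir$.

\medskip

The first two are immediate from the definitions. They show that the non-empty closed set $\bigcap_n\bigcup_{|w|=n}K_w$ is $G$-invariant, so (iii) follows from minimality.

\begin{lem}\label{lem:point} For every infinite reduced word $e=s_1s_2\dots$, the set $K_e$ is a single point.
\end{lem}

{\bf Proof.} Suppose first that $K_e$ contains an open arc $V$, and let $x\in V$. If $g(x)\in V$, then $K_{ge}\cap K_e$ is infinite, so $ge=e$. The stabilizer of $e$ in the free group $G$ is a cyclic group $\langle u\rangle$, possibly trivial. By minimality, the $u$-orbit of $x$ is dense in $V$. As $u$ is conjugate to a M\"obius transformation, it must be conjugate to an irrational rotation. This is impossible, because $u$ preserves the non-empty proper closed set $K_e$. Thus $K_e$ has empty interior.

Now suppose that $p\neq q$ belong to $K_e$. Let $A_n$ and $B_n$ be the components of $K_{s_1\dots s_n}$ containing $p$ and $q$ respectively. Both sequences of arcs are decreasing. Since $K_e$ contains no arc, $A_n\cap B_n=\emptyset$ for all large $n$. Put $w_n=s_1\dots s_{n-1}$. Then $(w_n^{-1}A_n,\,w_n^{-1}B_n)$ is a pair of components of $K_{s_n}$. There are finitely many such pairs, so the same pair occurs for two large indices $n<m$. The element $h=w_mw_n^{-1}\neq 1$ then satisfies
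$$h(A_n)=A_m\subseteq A_n,\qquad h(B_n)=B_m\subseteq B_n.$$
In particular $h$ has a fixed point, so it is conjugate to a hyperbolic or parabolic M\"obius transformation. Hence there is a point $a$ such that $h^k(y)\to a$ for all $y\in\cir$, with at most one exception. Since $A_n$ and $B_n$ are non-degenerate closed arcs, both contain $a$. This contradicts their disjointness. $\square$

\medskip

{\bf Proof of Proposition \ref{prop:free}.} Let $\delta>0$ be small. By (i), Lemma \ref{lem:point} and K\"onig's lemma, there is $m$ such that every $K_w$ with $|w|=m$ has diameter less than $\delta/2$, and so lies in an arc of length $\delta$. Let $g\in G$ have length at least $2m$. Let $v$ and $u$ be the prefixes of length $m$ of $g$ and $g^{-1}$ respectively.

If $x\notin K_u$, then by (iii), $x\in K_w$ for some $w\neq u$ of length $m$. Fewer than $m$ letters of $w$ cancel in the product $gw$. So the last letter of $w$ survives, and the reduced form of $gw$ begins with $v$. By (ii) and (i), $g(x)\in K_{gw}\subseteq K_v$. Thus $g$ maps the complement of $K_u$ into $K_v$. $\square$

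\vspace{1cm}

\section{An Infinitely Generated Example}

For $G\leq\Diff^{\omega}_{+}(\cir)$, call an open set $U$ {\em regular} if $g(U)\cap U=\emptyset$ for all $g\in G\setminus\{1\}$ and $\sup_{g\in G}\sup_U g'<\infty$. Let $\Omega(G)$ be the union of all regular sets. It is open and $G$-invariant. We begin with the group associated with Hirsch's construction \cite{H}.

\begin{lem}\label{lem:seed} There is an infinite Abelian torsion group $A\leq\Diff^{\omega}_{+}(\cir)$ such that $\Omega(A)$ is dense.
\end{lem}

{\bf Proof.} Consider the analytic double covering $P(x)=2x-\frac{3}{4\pi}\sin 2\pi x$ of the circle, and let $O=(-\frac16,\frac16)$. We have $\frac12\leq P'\leq\frac54$ on $O$, and $\frac54\leq P'\leq\frac72$ outside $O$. Since $0<P(\frac16)<\frac16$, the map $P$ sends $O$ injectively into itself. The open set $\bigcup_m P^{-m}(O)$ is dense, because an arc avoiding it would be stretched by a factor of at least $\frac54$ forever.

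Let $A_n$ be the deck group of $P^n$. It is cyclic of order $2^n$, it acts freely by analytic diffeomorphisms, and $A_n\subset A_{n+1}$. Put $A=\bigcup_nA_n$. It suffices to show that an open arc $U$ is regular whenever some $P^m$ maps it injectively into $O$.

Let $g\in A_n\setminus\{1\}$, where we may take $n\geq m$. Since $P^n$ is injective on $U$, we have $g(U)\cap U=\emptyset$. Let $x\in U$ and $y=g(x)$, so that $P^n(y)=P^n(x)\in O$. Let $k\in[m,n]$ be least with $P^k(y)\in O$. As $P^{n-k}$ is injective on $O$, we get $P^k(y)=P^k(x)$. Differentiating $P^n\circ g=P^n$ gives
$$g'(x)=\prod_{j<k}\frac{P'(P^jx)}{P'(P^jy)}\leq 7^m,$$
because the factors with $m\leq j<k$ are at most 1. $\square$

\medskip

The next lemma is a Klein combination which keeps track of derivatives.

\begin{lem}\label{lem:klein} Let $G\leq\Diff^{\omega}_{+}(\cir)$ be M\"obius-like with $\Omega(G)$ dense, and let $V$ be a non-empty open arc. There is a hyperbolic $c\in\PSL$ with attracting fixed point in $V$ such that $G'=\langle G,c\rangle$ is M\"obius-like and $\Omega(G')$ is dense.
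\end{lem}

{\bf Proof.} Choose a regular arc $U\subseteq V$ for $G$, and $L\geq 1$ with $g'\leq L$ on $U$ for all $g\in G$. Take disjoint closed arcs $D^+,D^-\subset U$, and let $D$ be their union. The arcs $g(D^{\pm})$, $g\in G$, are pairwise disjoint. Let $c$ be a high power of a hyperbolic M\"obius transformation with attracting point in $\inte D^+$ and repelling point in $\inte D^-$. Then, for $\epsilon=\pm1$, the map $c^{\epsilon}$ sends $\cir\setminus\inte D^{-\epsilon}$ into $\inte D^{\epsilon}$ with derivative at most $\frac{1}{2L}$.

Call an expression
$$w=c^{\epsilon_n}g_n\cdots c^{\epsilon_1}g_1 \qquad (n\geq 1,\ g_i\in G,\ \epsilon_i=\pm1)$$
{\em reduced} if $g_i\neq 1$ whenever $i\geq 2$ and $\epsilon_i=-\epsilon_{i-1}$. Every element of $G'\setminus G$ has the form $gw$, with $g\in G$ and $w$ reduced. By induction on $n$, if $w$ is reduced and $g_1(x)\notin\inte D^{-\epsilon_1}$, then
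\begin{equation}\label{eq:pp} w(x)\in c^{\epsilon_n}(\cir\setminus\inte D^{-\epsilon_n})\subset\inte D^{\epsilon_n},\qquad w'(x)\leq \frac{g_1'(x)}{2^nL}. \end{equation}

\medskip

We first show that $G'\in\mathbf{M}$. An element which is not conjugate into $G$ is conjugate to a reduced $w$ in which, moreover, $g_1\neq 1$ if $\epsilon_1=-\epsilon_n$. The arcs $D^{\epsilon_n}$ and $R=g_1^{-1}(D^{-\epsilon_1})$ are then disjoint. By (\ref{eq:pp}), $w$ maps $\cir\setminus R$ into $D^{\epsilon_n}$, and $w'\leq\frac12$ on $D^{\epsilon_n}$. So $w$ has exactly one fixed point outside $R$, and it is attracting. The expression
$$g_1w^{-1}g_1^{-1}=c^{-\epsilon_1}g_2^{-1}\cdots g_n^{-1}c^{-\epsilon_n}g_1^{-1}$$
is of the same kind, so it is a contraction of $D^{-\epsilon_1}$. Hence $w$ has exactly one fixed point in $R$, and it is repelling. Therefore $w$ is topologically conjugate to a hyperbolic M\"obius transformation.

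\medskip

Next we show that $\Omega(G')$ contains the sets
$$X=\Omega(G)\setminus GD \qquad \text{and} \qquad Y=\inte D^+\cap c(\inte D^-).$$
The arcs $g(D^{\pm})$ do not accumulate at a point of $\Omega(G)$, since only finitely many of them exceed any given length and a regular set meets each orbit at most once. So $X$ is open. It is also $G$-invariant, and it contains $U\setminus D$. Let $U'\subseteq X$ be regular for $G$. By (\ref{eq:pp}), the elements of $G'\setminus G$ map $U'$ into $GD$ with uniformly bounded derivative. Thus $U'$ is regular for $G'$, and $X\subseteq\Omega(G')$.

Let $x\in Y$, and let $w$ be reduced. Then (\ref{eq:pp}) applies at $x$, unless $g_1=1$ and $\epsilon_1=-1$. In that case $c^{-1}(x)\in D^-$, and (\ref{eq:pp}) applies at $c^{-1}(x)$ to the rest of $w$, if there is any. So $w(x)$ always lies in $D^-$ or in $c(\cir\setminus\inte D^-)$, and both sets are contained in $D\setminus Y$. As the non-trivial elements of $G$ move $D$ off itself, every non-trivial element of $G'$ moves $Y$ off itself. The same discussion bounds all derivatives on $Y$ by $L\sup(c^{-1})'$. Hence $Y$ is regular for $G'$.

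\medskip

Finally, suppose that $\Omega(G')$ is not dense, and let $T$ be a longest component of the complement of its closure. The arc $T$ meets $\Omega(G)$ and misses $X$, so it meets some $g(D^{\epsilon})$. Since $g(U\setminus D)\subseteq X$, it follows that $T\subseteq g(\inte D^{\epsilon})$. The arc $T_1=c^{-\epsilon}g^{-1}(T)$ is also a component. It misses $\inte D^{-\epsilon}$, for otherwise $T_1$ or $c(T_1)$ would meet $Y$. Therefore
$$|T|=|gc^{\epsilon}(T_1)|\leq L\cdot\frac{1}{2L}\,|T_1|<|T_1|,$$
which contradicts the choice of $T$. $\square$

\medskip

{\bf Proof of Theorem \ref{thm:example}.} Let $V_1,V_2,\dots$ be the open arcs with rational endpoints, and let $\Gamma_0=A$ be the countable group of Lemma \ref{lem:seed}. It is M\"obius-like, since an element of finite order is conjugate to a rotation. Using Lemma \ref{lem:klein} repeatedly, we obtain M\"obius-like groups $\Gamma_n=\langle\Gamma_{n-1},c_n\rangle$, where $c_n$ is hyperbolic with attracting fixed point $p_n\in V_n$. Their union $\Gamma$ is a countable M\"obius-like subgroup of $\Diff^{\omega}_{+}(\cir)$.

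A non-empty closed $\Gamma$-invariant set is infinite, because $A$ is infinite and acts freely. For each $n$, it thus contains a point other than the repelling point of $c_n$, and so it contains $p_n$. The points $p_n$ are dense, hence $\Gamma$ is minimal.

An infinite Abelian torsion subgroup of $\PSL$ is conjugate to a dense group of rotations, so it is minimal. But $A$ is not minimal, since it has a non-empty regular set. Therefore no homeomorphism conjugates $A$ into $\PSL$, and the same is true of $\Gamma$. $\square$

\vspace{1cm}

\end{document}
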